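\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbf H}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\GG}{\mathbf G}
\newcommand{\LL}{\mathbf L}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\epsilon}
\newcommand{\ft}{\mathfrak t}
\newcommand{\mcl}{\mathcal}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\SLE}{\operatorname{SLE}}

\title{Multifractal spectrum of harmonic measure\\ on critical lattice interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

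\begin{document}
\maketitle

\begin{abstract}
Consider a critical lattice interface in a domain of size $n$, and let $\omega$ be the hitting distribution on it of a simple random walk started at a macroscopic distance. Duplantier predicted that about $n^{f(\alpha)}$ sites have $\omega\approx n^{-\alpha}$, for an explicit function $f$. The analogous statement for the scaling limit, $\SLE_\kappa$, is a theorem of Gwynne, Miller and Sun. We prove the prediction on the lattice, for individual sites in the bulk of the interface, for critical site percolation, the critical FK--Ising model, loop-erased random walk, the uniform spanning tree and the harmonic explorer. We obtain all positive moments of $\omega$, the increasing half of the spectrum and the exponent of the largest atom. On the part of the interface which is accessible to a probe of slowly growing radius we obtain the entire spectrum. These results follow from a general theorem which assumes only that the driving function converges to Brownian motion uniformly over the past of the curve. No rate of convergence is needed.
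\end{abstract}

\tableofcontents

\section{Introduction}

Interfaces in critical planar lattice models are random fractal curves. For several models they are known to converge, as the mesh tends to zero, to the Schramm--Loewner evolution $\SLE_\kappa$ \cite{smi01,cn,lsw04,ss,cdhks}. A random walk which approaches such an interface hits it very unevenly: exposed sites receive far more than their share of harmonic measure, and sites in fjords receive far less. The multifractal spectrum records, for each $\alpha$, how many sites of an interface of size $n$ have harmonic measure about $n^{-\alpha}$.

Duplantier predicted this spectrum using quantum gravity, first for critical percolation \cite{dup99} and then for all conformally invariant interfaces \cite{dup00}. The prediction has been tested numerically on percolation and FK--Ising clusters, down to extremely small probabilities \cite{asz}. Its continuum counterpart is known. Beliaev and Smirnov \cite{bs} computed the average integral means spectrum of $\SLE$, Johansson Viklund and Lawler \cite{jvl} found the almost sure spectrum at the tip, and Gwynne, Miller and Sun \cite{gms} proved that the almost sure spectrum in the bulk of the $\SLE_\kappa$ curve is given by Duplantier's formula.

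These theorems do not determine the spectrum of the lattice models for which the prediction was made. The harmonic measure of a single site depends on all scales between $1$ and $n$, and the sites with a given exponent have atypical surroundings at each of them. Convergence to $\SLE$ describes only typical behavior at scales comparable to $n$. Polynomial rates of convergence \cite{br} reach only the scales above $n^{1-c}$.

Several other exponents have been brought down to the lattice scale, by arguments adapted to one model at a time. Examples are the arm exponents of percolation \cite{smw}, which include the exponent $4/3$ of the external perimeter \cite{ada}, and the growth exponent of loop-erased random walk \cite{ken,mas}. The lattice result closest to ours concerns the range of a simple random walk. Lawler \cite{law99} related its multifractal spectrum to the Brownian intersection exponents, which were then computed by Lawler, Schramm and Werner \cite{lsw01}. To our knowledge, the spectrum has not been determined for any of the interfaces considered here.

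In this article we prove Duplantier's formula for every lattice curve whose driving function converges to Brownian motion uniformly over the past of the curve. The proof of this general theorem uses no independence, correlation inequality, separation of arms or rate of convergence. It also does not use the theorem of \cite{gms}. The proof there relies on couplings with the Gaussian free field, whereas we work only with the forward Loewner flow, which is available on the lattice.

\subsection{Lattice multifractal spectrum definition}\label{sec-def}

The random walk moves on a lattice $\GG$, which is the square or the triangular lattice with unit edges. The curve moves on a connected, locally finite plane graph $\LL$ with straight edges. We assume that some rank two group of translations preserves both graphs. A \emph{lattice domain} is a bounded simply connected domain whose boundary is a union of edges of $\LL$.

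A \emph{lattice curve of size $n$} consists of a lattice domain $D$, a conformal map $F:D\to\HH$ with $|(F^{-1})'(i)|=n$, and a random simple path $\gamma$ in $\LL$ which runs through $D$ from $F^{-1}(0)$ to $F^{-1}(\infty)$. No regularity is required of $D$. We parameterize $\gamma$ so that $F(\gamma[0,t])$ has half-plane capacity $2t$. We write $g_t$, $W_t$ and $\mcl F_t$ for its Loewner maps, driving function and filtration, and set
\[
D_t=D\setminus\gamma[0,t],\qquad F_t=g_t\circ F-W_t,\qquad \rho_t(w)=\im w\,|(F_t^{-1})'(w)| .
\]
Up to a factor of two, $\rho_t(w)$ is the distance from $F_t^{-1}(w)$ to $\partial D_t$ in lattice units.

\begin{defn}\label{def-local}
A sequence of lattice curves with $n\to\infty$ is \emph{locally $\SLE_\kappa$} if for all $\ep,T>0$ there is an $R$ with the following property. For each curve in the sequence, each finite stopping time $\sigma$ and each $\mcl F_\sigma$-measurable $y>0$, on the event $\{\rho_\sigma(iy)\geq R\}$ the conditional law given $\mcl F_\sigma$ of
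\[
\big(y^{-1}(W_{\sigma+y^2t}-W_\sigma)\big)_{t\in[0,T]}
\]
is within Prokhorov distance $\ep$, for the uniform norm, of the law of $\sqrt\kappa$ times a standard Brownian motion.
\end{defn}

For a model with the domain Markov property, this says that the driving function converges uniformly in the shape of the domain. Convergence was formulated in this way in \cite{lsw04,ss}.

We observe the curve at a macroscopic time. Put $\Lambda=\log n$. Run $\gamma$ until time $1\wedge\inf\{t:|W_t|=\Lambda\}$, let it finish the current edge, and call the resulting time $\ft$. (The cutoff on $W$ is reached with probability $o(1)$.) Let $o$ be a vertex of $\GG$ nearest to $F^{-1}(5i)$. Start a simple random walk at $o$, moving continuously along the edges of $\GG$, and kill it when it meets $\partial D_\ft$. For a vertex $z\in D_\ft$ of $\GG$, the \emph{harmonic measure} $\omega(z)$ is the probability that the walk is killed at a point of $\gamma$ during a step from $z$. The \emph{bulk perimeter} is
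\[
\mcl P=\big\{z:\ \omega(z)>0,\ \ \im F(z)\geq 1/\Lambda,\ \ |F_\ft(z)|\geq 1/\Lambda\big\}.
\]
The last two conditions remove shrinking neighborhoods of $\partial D$ and of the tip, where the exponents are different. The bulk integral means spectrum in \cite{gms} is defined with the same exclusions.

For very small harmonic measures the prediction concerns the accessible perimeter, which we define by means of a probe, following Grossman and Aharony \cite{ga}. Fix any sequence $R_n\to\infty$ with $R_n=o(\log n)$. A site $z\in\mcl P$ is \emph{accessible} if there is a vertex $z^*$ which is joined to $z$ by a path of at most $10R_n$ edges of $\GG$ in $D_\ft$, and is joined to $o$ by a continuous path at distance at least $R_n$ from $\partial D_\ft$. Let $\mcl A\subset\mcl P$ be the set of accessible sites. The probe only selects sites; the measure $\omega$ is unchanged.

\subsection{Main results}

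For $\kappa>0$, $\alpha>1/2$ and $q>q_*:=-(4-\kappa)^2/(16\kappa)$, let
\begin{align}
f(\alpha)&=\alpha-\frac{(4+\kappa)^2}{8\kappa}\,\frac{(\alpha-1)^2}{2\alpha-1},\label{eq-f}\\
\tau(q)&=\frac{q-1}{2}+\frac{4+\kappa}{16\kappa}\Big(\sqrt{(4-\kappa)^2+16\kappa q}-4-\kappa\Big).\label{eq-tau}
\end{align}
These are the functions of \cite{dup00}. Both are concave, $\tau'$ maps $(q_*,\infty)$ onto $(1/2,\infty)$, and
\begin{equation}\label{eq-legendre}
f(\alpha)=q\alpha-\tau(q)\qquad\text{when }\tau'(q)=\alpha .
\end{equation}
Let $(\alpha_-,\alpha_+)$ be the interval where $f>0$, and let $\alpha_0=\frac12+\frac{4+\kappa}{2|4-\kappa|}$ be the point where $f$ is maximal. For $\kappa=4$ we have $\alpha_0=\alpha_+=\infty$. We say that $X=n^{x+o(1)}$ in probability if $\log X/\log n\to x$ in probability.

\begin{thm}\label{thm-main}
Let $\kappa>0$ and consider a sequence of lattice curves which is locally $\SLE_\kappa$.
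\begin{enumerate}[(i)]
\item For each $q>0$, $\ \EE\sum_{z\in\mcl P}\omega(z)^q=n^{-\tau(q)+o(1)}$.
\item For each $\alpha>\alpha_-$, $\ \#\{z\in\mcl P:\omega(z)\geq n^{-\alpha}\}=n^{f(\alpha\wedge\alpha_0)+o(1)}$ in probability.
\item $\max_{z\in\mcl P}\omega(z)=n^{-\alpha_-+o(1)}$ in probability.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm-acc}
In the same setting, the accessible sites have the entire predicted spectrum.
\begin{enumerate}[(i)]
\item For each $q>q_*$, $\ \EE\sum_{z\in\mcl A}\omega(z)^q=n^{-\tau(q)+o(1)}$.
\item If $\alpha_-<\alpha_1<\alpha_2<\alpha_+$, then in probability
\[
\#\{z\in\mcl A: n^{-\alpha_2}\leq\omega(z)\leq n^{-\alpha_1}\}=n^{\max_{[\alpha_1,\alpha_2]}f+o(1)} .
\]
\item If $\kappa\neq4$, then $\min_{z\in\mcl A}\omega(z)=n^{-\alpha_++o(1)}$ in probability.
\end{enumerate}
\end{thm}

In Appendix~\ref{sec-models} we deduce Definition~\ref{def-local} for the classical models from the known convergence results. This gives the following.

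\begin{cor}\label{cor-models}
Theorems~\ref{thm-main} and~\ref{thm-acc} hold for
\begin{enumerate}[(a)]
\item the exploration path of critical site percolation on the triangular lattice, with $\kappa=6$;
\item the interface of the critical FK--Ising model on the square lattice, with $\kappa=16/3$;
\item chordal loop-erased random walk on the square lattice, with $\kappa=2$;
\item the Peano curve of the uniform spanning tree on the square lattice, with $\kappa=8$;
\item the harmonic explorer, with $\kappa=4$.
\end{enumerate}
\end{cor}

\begin{remark}
For percolation, $q_*=-1/24$ and
\[
\tau(q)=(q-1)\Big(\frac12+\frac{5}{\sqrt{24q+1}+5}\Big),
\]
which is the formula of \cite{dup99}. There are $n^{4/3+o(1)}$ accessible sites, and their harmonic measures range from $n^{-(19+4\sqrt{21})+o(1)}$ to $n^{-(19-4\sqrt{21})+o(1)}$. The whole interface has $n^{7/4+o(1)}$ sites \cite{smw}, while $f\leq4/3$. So some restriction to accessible sites is needed in Theorem~\ref{thm-acc}. For the FK--Ising model $\alpha_-=37-2\sqrt{330}$, and for loop-erased random walk $\alpha_-=7-2\sqrt{10}$.
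\end{remark}

\begin{remark}
Convergence to $\SLE$ is also known for the spin Ising model \cite{cdhks}, and has recently been announced for the square lattice random-cluster models with cluster weight in $[1,4]$ \cite{oai}. Our theorems apply to such a model as soon as its convergence is put in the uniform form of Definition~\ref{def-local}. We do not check this here.
\end{remark}

\subsection{Outline}

Fix a vertex $z$ and write $Z_t=F_t(z)=X_t+iY_t$. If $z$ lies next to the curve, then $Y_\ft$ is a continuum substitute for $\omega(z)$. The process $Z$ goes through two phases. While the curve approaches $z$, $|Z|$ decreases from order one to a power of $1/n$. While the curve moves away, $|Z|$ returns to order one. The imaginary part decreases in both phases. For Brownian driving each phase has its own martingale. Section~\ref{sec-prelim} introduces a pair of martingales with the same homogeneity in $Z$, so that one can pass from the first to the second at the turning point.

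On the lattice these processes are approximate martingales only when $\rho_t(i|Z_t|)$ is large. This fails when the curve has to pass through a corridor of bounded width, and we know nothing about its law there. Such corridors occur with polynomial probability, so they cannot be discarded. Moreover, inside them the random walk and Brownian motion decay at different exponential rates, so $Y_\ft$ is no longer a good substitute for $\omega(z)$.

We deal with both problems by measuring only the wide part of the hyperbolic geodesic from $z$ to the target of the curve. In Section~\ref{sec-rw} we bound $\omega(z)$ in terms of this wide length. In Section~\ref{sec-one} we show that the wide length satisfies the large deviation bounds of $\SLE$. To do so we multiply each increment of the logarithm of the martingale by a slowly varying cutoff of the local width. This leaves a supermartingale which ignores the narrow corridors. The key point is that the weighted increments still telescope (Lemma~\ref{lem-tel}), roughly because the curve must leave through the same corridors by which it entered. The upper bounds follow in Section~\ref{sec-upper}.

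In Section~\ref{sec-two} we define good points, for which both phases proceed at prescribed speeds, and prove a two point estimate. As in \cite{gms}, the lower bounds come from a second moment argument. Here the decorrelation takes place in time: the fine scales of two good points are traced during disjoint time intervals. Section~\ref{sec-lower} completes the proofs.

\section{Preliminaries}\label{sec-prelim}

\subsection{Basic notation}

We write $a\preceq b$ if $a\leq Cb$, and $a\asymp b$ if $a\preceq b\preceq a$. Constants may depend on $\kappa$, the lattices and the exponent under discussion. Other dependence is indicated by a subscript or in the text. Constants never depend on $n$, on the vertex considered or on the realization of $\gamma$, and $n$ is always assumed to be large. A \emph{vertex} is a vertex of $\GG$. The hyperbolic metric of $\HH$ is $|dw|/\im w$.

\subsection{Conformal maps}

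Let $\phi$ map a bounded simply connected domain $\Omega$ conformally onto $\HH$, and put $\rho(w)=\im w\,|(\phi^{-1})'(w)|$. We use four classical facts.
\begin{enumerate}
\item[(K)] (Koebe; \cite[Section~1.3]{pom}.) We have $\rho(w)/2\leq\dist(\phi^{-1}(w),\partial\Omega)\leq2\rho(w)$, and $\log\rho$ is $2$-Lipschitz in the hyperbolic metric. The ratio $|\phi^{-1}(w)-\phi^{-1}(w')|/\rho(w)$ is bounded above in terms of the hyperbolic distance from $w$ to $w'$, and is bounded below when that distance is at least $1$.
\item[(B)] (Beurling; \cite[Section~3.8]{lawbook}.) If $E\subset\Omega$ is connected and has diameter at most $\eta\rho(i)$, then $\phi(E)$ has spherical diameter $O(\eta^{1/2})$.
\item[(C)] (Short crosscuts; \cite[Corollary~4.18]{pom}.) For each $y>0$ there are geodesic rays from $iy$ to points of $[y/2,y]$ and of $[-y,-y/2]$ whose preimages have length $O(\rho(iy))$. We call the union of these preimages $\Gamma_y$. Note that $\phi(\Gamma_y)\subset\{y/2\leq|w|\leq y\}$.
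\item[(GH)] (Gehring--Hayman; \cite[Theorem~4.20]{pom}.) The Euclidean diameter of a hyperbolic geodesic segment in $\Omega$ is at most a constant times that of any path in $\Omega$ with the same endpoints.
\end{enumerate}

\subsection{The Loewner flow of a point}

For $z\in D_t$ let
\[
Z_t=F_t(z)=X_t+iY_t,\quad \theta_t=\arg Z_t,\quad S_t=\sin\theta_t,\quad \Upsilon_t=\rho_t(Z_t),\quad A_t=\log(Y_0/Y_t).
\]
The Loewner equation gives
\begin{equation}\label{eq-flow}
dA_t=\frac{2\,dt}{|Z_t|^2},\qquad dX_t=X_t\,dA_t-dW_t,\qquad d\log\Upsilon_t=-2S_t^2\,dA_t .
\end{equation}
In particular $d(Y_t^2)\geq-4\,dt$ and $|d\log\Upsilon_t|\leq4\,dt/Y_t^2$.

The hull at time $t$ has height at most $2\sqrt t$, and its real parts lie in the range of $W|_{[0,t]}$. The point $F^{-1}(5i)$ has $Y_t>4$ and $\Upsilon_t\asymp n$ for $t\leq2$. By (K) and (B), finishing the last edge in the definition of $\ft$ changes $t$ and $W$ by $o(1)$, and
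\begin{equation}\label{eq-macro}
\rho_t(w)=n\Lambda^{O(1)}\qquad\text{whenever } t\leq\ft,\ \ \im w\geq\Lambda^{-2},\ \ |w|\leq\Lambda^2 .
\end{equation}
Let $\mcl V$ be the deterministic set of vertices $z$ with $F(z)\in[-2\Lambda,2\Lambda]\times[1/(2\Lambda),3]$. Then $\#\mcl V=n^{2+o(1)}$ by \eqref{eq-macro}, and $\mcl P\subset\mcl V$ by (B). For $z\in\mcl V$ and $t\leq\ft$ we have $|Z_t|\preceq\Lambda$.

The vertical ray above $Z_t$ is the image of the geodesic from $z$ to the target of $\gamma$. The next lemma says that the width of $D_t$ along this geodesic changes appreciably only at heights comparable to $|Z_t|$.

\begin{lem}\label{lem-width}
For fixed $y\geq Y_t$ and fixed $m\geq1$,
\begin{align}
\Big|\frac{d}{dt}\log\rho_t(X_t+iy)\Big|&\leq 6\,\frac{|Z_t|}{y}\,\frac{dA_t}{dt},\label{eq-above}\\
\Big|\frac{d}{dt}\log\rho_t(X_t+imY_t)\Big|&\leq 4\,mS_t\,\frac{dA_t}{dt}.\label{eq-below}
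\end{align}
\end{lem}
\begin{proof}
The function $(t,u)\mapsto\rho_t(u-W_t)$ is $C^1$. Let $u$ move with velocity $V$, and put $w=u-W_t$. If $V=2/w$, then $u$ follows the Loewner flow and the logarithmic derivative is $-4(\im w)^2/|w|^4$ by \eqref{eq-flow}. For general $V$, (K) bounds its absolute value by
\[
\frac{4(\im w)^2}{|w|^4}+\frac{2|V-2/w|}{\im w}.
\]
In both cases of the lemma $|w|\geq|Z|$. For $w=X+iy$ we have $|V|\leq2/|Z|$, so the two terms are at most $4/(y|Z|)$ and $8/(y|Z|)$. For $w=X+imY$ we have $V=2\bar w/|Z|^2$, so
\[
|V-2/w|=\frac{2(|w|^2-|Z|^2)}{|w||Z|^2}\leq \frac{2m^2Y^2}{|Z|^3},
\]
and each of the two terms is at most $4mY/|Z|^3$.
\end{proof}

\begin{lem}\label{lem-probe}
If $z\in\mcl V\cap D_\ft$ is joined to $o$ by a path at distance at least $r$ from $\partial D_\ft$, then $\rho_\ft(X_\ft+iy)\succeq r$ for all $y\in[Y_\ft,3]$. For every $z\in\mcl V\cap D_\ft$ such a path exists with $r$ equal to a positive constant.
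\end{lem}
\begin{proof}
For $y\leq2Y_\ft$ use (K). For larger $y$ the path meets the crosscut $\Gamma_y$ of (C) for the map $F_\ft-X_\ft$, so $\Gamma_y$ has length at least $r$. For the last statement, note that $D_\ft$ is a lattice domain. Join $z$ to $o$ through a chain of faces of $\LL$, crossing edges at their midpoints. By periodicity there are only finitely many local configurations.
\end{proof}

\subsection{SLE martingales}\label{sec-mart}

In this subsection $W$ is $\sqrt\kappa$ times a Brownian motion. Then
\[
d\log Z_t=(2-\kappa/2)Z_t^{-2}\,dt-Z_t^{-1}\,dW_t .
\]
By It\^o's formula the drift of $\Phi=|Z|^rY^p\Upsilon^{-l}$ is $\Phi|Z|^{-2}$ times
\[
r(2-\kappa/2)(1-2S^2)+\tfrac\kappa2r^2(1-S^2)-2p+4lS^2 .
\]
It vanishes when $p=r(\kappa r+4-\kappa)/4$ and $l=r(\kappa r+8-2\kappa)/8$. These are the local martingales of \cite{sw} with one interior force point. For $q>q_*$ put
\[
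v=\sqrt{(1-\kappa/4)^2+\kappa q}>0,\quad \nu=\frac{2v-2}{\kappa}+\frac12,\quad \beta=\frac{4(v+1)}{\kappa},\quad \lambda=2+\tau(q),\quad \lambda_0=\lambda-\frac{\kappa\beta}{8}.
\]
The choices $r=\nu-\beta$ and $r=\nu$ give the local martingales
\begin{equation}\label{eq-MN}
M=|Z|^{q+\nu}S^{q+\beta}\Upsilon^{-\lambda},\qquad N=|Z|^{q+\nu}S^{q}\Upsilon^{-\lambda_0}.
\end{equation}
We also use \eqref{eq-MN} to define $M$ and $N$ for lattice curves.

If $A$ is used as the time parameter, then $(\log|Z|,\theta)$ solves an equation with bounded smooth coefficients, and $M$ and $N$ are true martingales. As in \cite{jvl}, we weight by them and follow the angle in the time $u=\log(\Upsilon_0/\Upsilon)$. Weighting by $\Phi$ gives $W$ the drift $-\kappa r\cos\theta/|Z|$. Hence
\begin{equation}\label{eq-theta}
d\theta=\frac\kappa8(1\pm\beta)\cot\theta\,du+\frac{\sqrt\kappa}{2}\,dB_u ,
\end{equation}
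with the plus sign for $M$ and the minus sign for $N$.

With the plus sign, $\theta$ never reaches $\{0,\pi\}$, and its invariant density is proportional to $\sin^{1+\beta}\theta$. The stationary mean of $dA/du=1/(2\sin^2\theta)$ is
\begin{equation}\label{eq-h}
h:=\frac{\beta+1}{2\beta},\qquad\text{and}\qquad h\Big(1+\frac1v\Big)=\frac12+\frac{4+\kappa}{8v}=\tau'(q).
\end{equation}
With the minus sign, $\theta$ behaves near each endpoint like a Bessel process of dimension $2-\beta<2$. It reaches $\{0,\pi\}$ in a $u$-time which is tight, uniformly in $\theta_0$. Under this second law,
\begin{equation}\label{eq-out}
\log(|Z|/|Z_0|)=vA+O(u)+\big(\text{a martingale with quadratic variation at most }\kappa A/2\big).
\end{equation}

\section{Random walk estimates}\label{sec-rw}

In this section the curve is fixed. We bound the Green's function of the walk in terms of the widths along a geodesic. A walk which closes a circuit around a boundary point of a simply connected domain must have met the boundary. Since it closes a circuit in each dyadic annulus with probability bounded below, a walk started within distance $r\geq1$ of the boundary travels distance $Kr$ before being killed with probability $O(K^{-c})$. We call this the \emph{circuit estimate}.

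\begin{lem}\label{lem-scale}
Let $\phi:\Omega\to\HH$ be as in Section~\ref{sec-prelim} and kill the walk on $\partial\Omega$. Put $U_y=\{|\phi|\leq y\}$ and $B_y=\{|\phi-iy|<y/2\}$. There is a constant $C$, and for each $\delta\in(0,1/20)$ there is an $R(\delta)$, such that the following hold.
\begin{enumerate}[(a)]
\item If $\rho(i)\geq R(\delta)$, then from any vertex of $U_\delta$ the walk reaches a vertex outside $U_1$ with probability at most $C\delta$.
\item If $\rho(i)\geq R(\delta)$, then from any vertex of $B_\delta$ the walk reaches a vertex of $B_1$ with probability at least $\delta/C$.
\item For each $c_0>0$ there is a $\delta>0$ such that, if $\rho(iy)\geq c_0$ for all $y\in[\delta,1]$, then the probability in (a) is at most $1/12$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $\rho=\rho(i)$.

(a) The walk must first traverse an edge which meets $\Gamma_{4\delta}$. By (B), (C) and (K) we may therefore assume that it starts in $U_{5\delta}$, within distance $C_\delta\rho$ of $\phi^{-1}(i)$. Stop it when it comes within $\eta\rho$ of $\partial\Omega$. By the circuit estimate and (B), we can choose $\eta=\eta(\delta)$ so that, except with probability $\delta$, a walk stopped in $U_{3/4}$ is killed before it leaves $U_1$.

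It remains to bound the probability of leaving $U_{3/4}$ no later than the stopping time. By the circuit estimate, this time is at most $C_\delta\rho^2$ except with probability $\delta$. By Donsker's theorem, for large $\rho$ we can couple the walk with a Brownian motion from the same point so that, except with probability $\delta$, they stay within $\eta\rho/100$ of each other for this long. Until the walk is stopped, the Brownian motion then stays in $\Omega$, within hyperbolic distance $1/10$ of the walk. If the walk leaves $U_{3/4}$, the Brownian motion thus leaves $U_{1/2}$ before hitting $\partial\Omega$. By conformal invariance this has probability $O(\delta)$.

(b) With probability at least a constant times $\delta$, Brownian motion from a point of $B_\delta$ reaches $\{|\phi-i|<1/4\}$ while its image stays in a compact subset of $\HH$ depending only on $\delta$. By (K) such a path stays at distance $\succeq_\delta\rho$ from $\partial\Omega$ and has diameter $\preceq_\delta\rho$. Now apply Donsker's theorem.

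(c) Let $\delta=e^{-10(J+1)}$ with $J$ large. Let $\rho_*$ be the least of the numbers $\rho(ie^{-10j})$, $1\leq j\leq J$, and let $x_*\in\Omega$ be the corresponding point. Consider a path in $\Omega$ from $U_\delta$ to the complement of $U_1$. The geodesic between its endpoints passes within hyperbolic distance $1$ of each point $\phi^{-1}(ie^{-10j})$. By (K) it contains $J$ points at mutual distances $\succeq\rho_*$. By (GH) the path has diameter $\succeq J^{1/2}\rho_*$. By (C) the path meets a disk of radius $O(\rho_*)$ about $x_*$, and this disk also meets $\partial\Omega$.

So for large $J$ the path crosses an annulus about $x_*$ with radii $r\asymp J^{1/4}\rho_*$ and $J^{1/4}r$, whose inner disk meets $\partial\Omega$. Moreover $r$ is large, because $\rho_*\geq c_0$. From its first visit to within distance $1$ of the circle of radius $J^{1/8}r$, the walk closes a circuit in the annulus before leaving it with probability at least $11/12$, if $J$ is large enough. In that case it is killed before it completes the crossing.
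\end{proof}

Let $G(z)$ be the expected number of visits to $z$ by the walk from $o$ killed on $\partial D_\ft$. Then $G(z)/6\leq\omega(z)\leq G(z)$ for $z\in\mcl P$. Also $G$ changes by at most a factor of $6$ along any edge contained in $D_\ft$.

\begin{prop}\label{prop-rw}
There is a $c>0$ such that for each $\ep\in(0,1)$ there are $R$ and $C$ with the following properties. Let $z\in\mcl V\cap D_\ft$, and evaluate $X,Y,Z,A,\rho$ at time $\ft$. Then
\begin{align}
G(z)&\leq\Lambda^Ce^{-cA},\label{eq-crude}\\
G(z)&\leq\Lambda^C\exp\Big(-(1-\ep)\int_Y^{|Z|}\one_{\{\rho(X+iy)\geq R\}}\frac{dy}{y}\Big).\label{eq-Gup}
\end{align}
If $\rho(X+iy)\geq R$ for all $y\in[Y,3]$, then also
\begin{equation}\label{eq-Glow}
G(z)\geq\Lambda^{-C}e^{-(1+\ep)A}.
\end{equation}
\end{prop}
\begin{proof}
Take $\phi=F_\ft-X$, and note that $A=\log(1/Y)+O(\log\Lambda)$. Let $p(x)$ be the probability that the walk from $x$ reaches $o$. By symmetry $G(z)=p(z)G(o)$, and $1\leq G(o)\preceq\Lambda$ by the circuit estimate.

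Let $p^*(y)$ be the maximum of $p$ over the vertices of $U_y$. This is nondecreasing in $y$, and $p(z)\leq p^*(Y)$. For $y\leq1$ we have $o\notin U_y$, and the first vertex outside $U_y$ which the walk reaches has $p\leq6p^*(y)$. By Lemmas~\ref{lem-probe} and~\ref{lem-scale}(c), there is a fixed $\delta$ with $p^*(\delta y)\leq p^*(y)/2$ whenever $Y/\delta\leq y\leq1$. This gives \eqref{eq-crude}.

Now choose $\delta$ so that the constant of Lemma~\ref{lem-scale} satisfies $6C\leq\delta^{-\ep}$, and put $R=\delta^{-2}R(\delta)$. Suppose that $[\delta^{j+1},\delta^j]\subset[Y,1]$ contains a height $y$ with $\rho(X+iy)\geq R$. Then $\rho(X+i\delta^j)\geq R(\delta)$ by (K), so $p^*(\delta^{j+1})\leq\delta^{1-\ep}p^*(\delta^j)$ by Lemma~\ref{lem-scale}(a). Heights above $1$ contribute $O(\log\Lambda)$ to the integral, so \eqref{eq-Gup} follows.

For \eqref{eq-Glow}, use Lemma~\ref{lem-scale}(b) to lead the walk from $z\in B_Y$ through $B_{Y/\delta},B_{Y/\delta^2},\dots$ to some $B_y$ with $y\in[3\delta,3]$. Each stage has probability at least $\delta^{1+\ep}$. By \eqref{eq-macro}, a chain of $O(\log\Lambda)$ Whitney disks of radii $n\Lambda^{O(1)}$ leads from there to $o$. The walk follows this chain with probability $\Lambda^{-O(1)}$, and then hits $o$ with probability $\succeq1/\Lambda$.
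\end{proof}

\section{One point estimate}\label{sec-one}

From now on the curves are locally $\SLE_\kappa$. Given a cutoff function $\chi:(0,\infty)\to[0,1]$, define the \emph{wide length}
\[
L_t=\int_{Y_t}^{|Z_t|}\chi\big(\rho_t(X_t+iy)\big)\frac{dy}{y}=\int_1^{1/S_t}\chi\big(\rho_t(X_t+imY_t)\big)\frac{dm}{m}.
\]

\begin{prop}\label{prop-one}
Let $q>q_*$ and $\ep,R>0$. There is a cutoff $\chi$, equal to $0$ on $(0,R]$ and to $1$ near $\infty$, such that the following holds for large $n$. For all $z\in\mcl V$, $a\geq\log n$ and $\ell\in\mathbf R$,
\begin{equation}\label{eq-one}
\PP\Big(z\in D_\ft,\ \ \Upsilon_\ft\leq\Lambda,\ \ |Z_\ft|\geq\tfrac1{2\Lambda},\ \ A_\ft\leq a,\ \ qL_\ft\leq\ell\Big)\leq n^{-2-\tau(q)}e^{\ell+3\ep a}.
\end{equation}
\end{prop}

\subsection{A single step}

Fix $z\in\mcl V$. Let $\sigma_0=0$, and let $\sigma_{k+1}$ be the first $t>\sigma_k$ with
\[
t-\sigma_k=|Z_{\sigma_k}|^2/100\qquad\text{or}\qquad|W_t-W_{\sigma_k}|=|Z_{\sigma_k}|/10 .
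\]
We call $[\sigma_k,\sigma_{k+1}]$ the $k$th \emph{step}, and write $\Delta_k$ for the increment of a process over it. During a step $|Z_t-Z_{\sigma_k}|\leq|Z_{\sigma_k}|/5$, and each of $A$, $\log S$ and $\log\Upsilon$ changes by at most $1$. The \emph{width} of the step is $\varrho_k=\rho_{\sigma_k}(i|Z_{\sigma_k}|)$.

\begin{lem}\label{lem-step}
For each $\ep>0$ there are $\eta,R_0>0$ such that on $\{\varrho_k\geq R_0\}$, for $\Phi\in\{M,N\}$ and all $s\in[0,1]$,
\[
\EE\big[\exp(s\,\Delta_k\log\Phi-\ep\,\Delta_kA)\,\big|\,\mcl F_{\sigma_k}\big]\leq e^{-\eta}.
\]
\end{lem}
\begin{proof}
Rescale so that $Z_{\sigma_k}=e^{i\theta}$. By \eqref{eq-flow}, the exponent is a linear combination of the increment of $\log|Z|$ and the integrals of $|Z|^{-2}$ and $Y^2|Z|^{-4}$ over the step. It therefore extends to $\theta\in\{0,\pi\}$. It is a bounded function of $(\theta,s,W)$, and is jointly continuous at every $W$ where the length of the step is continuous. This includes almost every Brownian path.

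For Brownian driving, $\exp(\Delta_k\log\Phi)$ has mean $1$ by optional stopping, and by continuity this also holds for $\theta\in\{0,\pi\}$. Its $s$th power has mean at most $1$ by Jensen's inequality. Since $\Delta_kA>0$, the expectation in the lemma is strictly less than $1$. By compactness it is at most $e^{-2\eta}$ for some $\eta>0$ and all $(\theta,s)\in[0,\pi]\times[0,1]$. Definition~\ref{def-local} and the same compactness give the lemma.
\end{proof}

\subsection{Telescoping with a cutoff}

Call a step \emph{wide} if $\varrho_k\geq R_0$, and let $V_j$ be the number of wide steps with index less than $j$. Put $\chi_k=\chi(\varrho_k)$. The wide length of the remaining part of the geodesic is
\[
L'_t=\int_{|Z_t|}^{\Lambda^2}\chi\big(\rho_t(X_t+iy)\big)\frac{dy}{y}.
\]

\begin{lem}\label{lem-tel}
There is an absolute constant $C_0$ with the following property. Suppose that $\chi=0$ on $(0,C_0R_0]$ and that $x\mapsto\chi(e^x)$ is $\delta$-Lipschitz, where $\delta\leq1$. If $\sigma_j\leq\ft$, then
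\begin{align}
\sum_{k<j}\chi_k\,\Delta_k\log|Z|&=L'_0-L'_{\sigma_j}+O\big(\delta(A_{\sigma_j}+V_j)\big),\label{eq-tel1}\\
\sum_{k<j}\chi_k\,\Delta_k\log S&=L_0-L_{\sigma_j}+O\big(\delta(A_{\sigma_j}+V_j)\big),\label{eq-tel2}
\end{align}
with absolute implicit constants. Also, $L$ changes by $O(1)$ within any step.
\end{lem}
\begin{proof}
Split $\Delta_kL'$ into the change of the integrand over $y\geq|Z_{\sigma_k}|$ and the change of the lower limit. By \eqref{eq-above}, the integrand at height $y$ changes by $O(\delta\,\Delta_kA\,|Z_{\sigma_k}|/y)$. This integrates to $O(\delta\,\Delta_kA)$.

For $y$ between $|Z_{\sigma_k}|$ and $|Z_{\sigma_{k+1}}|$, \eqref{eq-above} and (K) show that $\rho_{\sigma_{k+1}}(X_{\sigma_{k+1}}+iy)$ is within an absolute factor $C_0$ of $\varrho_k$. So the change of the lower limit contributes $-\chi_k\Delta_k\log|Z|+O(\delta)$. If the step is not wide, then this contribution and $\chi_k$ are both zero. Summing over $k$ gives \eqref{eq-tel1}.

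For $L$ use the integral in the variable $m$. By \eqref{eq-below}, the integrand changes by $O(\delta\,\Delta_kA\,mS_{\sigma_k})$, which integrates to $O(\delta\,\Delta_kA)$ over $m\leq1/S_{\sigma_k}$. After increasing $C_0$, the change of the upper limit contributes $-\chi_k\Delta_k\log S+O(\delta)$ for a wide step and zero otherwise. This gives \eqref{eq-tel2}. The same estimates apply to an initial part of a step, which proves the last statement.
\end{proof}

The errors in Lemma~\ref{lem-tel} do not involve the number of narrow steps. This is essential, since Definition~\ref{def-local} gives no information about those steps.

\subsection{Proof of Proposition~\ref{prop-one}}

Take $\eta$ and $R_0$ from Lemma~\ref{lem-step}. Let $\delta>0$ be small, to be chosen at the end in terms of $\eta$, $\ep$ and $q$. Choose $\chi$ as in Lemma~\ref{lem-tel}, vanishing also on $(0,R]$ and equal to $1$ on some interval $[R_1,\infty)$.

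Let $k_*$ be the first $k$ with $\Upsilon_{\sigma_k}\leq e^2\Lambda$ and $S_{\sigma_k}\geq1/a$. Put $\Phi^k=M$ for $k<k_*$ and $\Phi^k=N$ for $k\geq k_*$. Define
\[
\mcl X_j=\exp\Big(\sum_{k<j}\chi_k\,\Delta_k\log\Phi^k-\ep A_{\sigma_j}+\eta V_j\Big).
\]
This is a positive supermartingale with $\mcl X_0=1$. Indeed, wide steps are covered by Lemma~\ref{lem-step}. In any other step $\chi_k=0$, so $\mcl X$ decreases.

Suppose that the event in \eqref{eq-one} occurs, and let $j$ be the last index with $\sigma_j\leq\ft$. This is finite because $|Z|$ is bounded below on $[0,\ft]$. We will show that $\mcl X_j$ is large. All terms $o(a)$ below are uniform in $a\geq\log n$.

While $\Upsilon$ decreases from $e\Lambda$ to $\Lambda$ we have $\int2S^2\,dA=1$. Hence $S\geq(2a)^{-1/2}$ at some time in this interval. Looking at the step which contains that time, we find that $k_*\leq j$ and $\Lambda\leq\Upsilon_{\sigma_{k_*}}\leq e^2\Lambda$.

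We have $0\leq L'\leq\log(\Lambda^2/|Z|)$ and $0\leq L\leq\log(1/S)$. So $L'_0$, $L'_{\sigma_j}$, $L_0$ and $L_{\sigma_{k_*}}$ are all $O(\log a)$. By Lemma~\ref{lem-tel}, up to errors $o(a)+O(\delta(a+V_j))$,
\begin{equation}\label{eq-sums}
\sum_{k<j}\chi_k\Delta_k\log|Z|=0,\qquad \sum_{k<j}\chi_k\Delta_k\log S=-L_\ft,\qquad \sum_{k<k_*}\chi_k\Delta_k\log S=0 .
\end{equation}

Next we treat $\Upsilon$. If $k<k_*$ and $\chi_k<1$, then $\varrho_k\leq R_1$ while $\Upsilon_{\sigma_k}\geq\Lambda$. The hyperbolic distance from $Z$ to $i|Z|$ is at most $1+\log(1/S)$, so (K) gives $S_{\sigma_k}^2\preceq R_1/\Lambda$. By \eqref{eq-flow}, these steps together change $\log\Upsilon$ by $O(R_1a/\Lambda)=o(a)$. Moreover $\Upsilon_0=n\Lambda^{O(1)}$, and $\Upsilon_\ft\succeq1$ by Lemma~\ref{lem-probe}. Therefore
\begin{equation}\label{eq-sums2}
\sum_{k<k_*}\chi_k\Delta_k\log\Upsilon=-\log n+o(a),\qquad \sum_{k_*\leq k<j}\chi_k\Delta_k\log\Upsilon=o(a).
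\end{equation}

Substituting \eqref{eq-sums} and \eqref{eq-sums2} into \eqref{eq-MN} gives
\[
\log\mcl X_j\geq\lambda\log n-qL_\ft-\ep a-o(a)-C\delta a+(\eta-C\delta)V_j ,
\]
where $C$ depends only on $q$ and $\kappa$. Choose $\delta$ with $C\delta\leq\eta\wedge\ep$. Then $\log\mcl X_j\geq\lambda\log n-\ell-3\ep a$ for large $n$. Since $\lambda=2+\tau(q)$, the maximal inequality for positive supermartingales gives \eqref{eq-one}. \qed

\section{Upper bounds for the multifractal spectrum}\label{sec-upper}

\begin{prop}\label{prop-upper}
Let $q>q_*$ and $\ep>0$. Put $\mcl S=\mcl P$ if $q>0$ and $\mcl S=\mcl A$ if $q\leq0$. For large $n$ and all integers $j\geq0$,
\[
\EE\,\#\{z\in\mcl S: e^{-j-1}<\omega(z)\leq e^{-j}\}\leq n^{-\tau(q)+\ep}e^{(q+\ep)j}.
\]
\end{prop}
\begin{proof}
We may assume that $\ep$ is small, and it suffices to prove the bound with a constant multiple of $\ep$ in place of $\ep$. Take $R$ from Proposition~\ref{prop-rw}, and then $\chi$ from Proposition~\ref{prop-one}. Let $z$ be one of the sites being counted, so that $G(z)\asymp e^{-j}$.

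Suppose that $q>0$. We have $\Upsilon_\ft\leq2$. By \eqref{eq-crude}, $A_\ft\leq a:=C(j+\log n)$, where $C$ does not depend on $\ep$. By \eqref{eq-Gup}, $L_\ft\leq(1+2\ep)j+o(\log n)$. So the event of \eqref{eq-one} occurs with $\ell=qj+O(\ep a)$. Now sum over the $n^{2+o(1)}$ vertices of $\mcl V$.

Suppose that $q\leq0$, and consider the vertex $z^*$ from the definition of accessibility. By (B) it lies in $\mcl V$ and has $|Z_\ft|\geq1/(2\Lambda)$. Since $R_n=o(\log n)$, it has $\Upsilon_\ft\leq\Lambda$ and $G(z^*)=e^{-j}n^{o(1)}$. Again $A_\ft\leq a$. By Lemma~\ref{lem-probe} and \eqref{eq-macro}, the widths along its geodesic are $\succeq R_n$ up to height $3\vee|Z_\ft|$. Since $R_n\to\infty$, the cutoff equals $1$ there, and $L_\ft=A_\ft+O(\log\Lambda)$. By \eqref{eq-Glow}, $L_\ft\geq(1-\ep)j-o(\log n)$. So the event of \eqref{eq-one} occurs for $z^*$ with $\ell=qj+O(\ep a)$. Each $z^*$ serves $O(R_n^2)$ sites, and we conclude as before.
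\end{proof}

\section{Two point estimate}\label{sec-two}

Fix $\alpha>1/2$ and let $q>q_*$ solve $\tau'(q)=\alpha$. We use the constants $v,\nu,\beta,\lambda,h$ of Section~\ref{sec-mart}. Fix a small $\ep>0$. Below we choose a large $T$ and then a large $K$, both depending on $\ep$. A subscript $T$ on a constant allows it to depend on $\ep$, $T$ and $K$.

\subsection{Events at one scale}

A \emph{block} for a point $z$ is a time interval $[s,s']$ of one of the following two kinds.
\begin{itemize}
\item An \emph{inward block} starts with $\theta_s\in[\pi/4,3\pi/4]$ and ends when $\Upsilon=e^{-T}\Upsilon_s$. It \emph{succeeds} if $s'<\infty$, $\theta_{s'}\in(\pi/4,3\pi/4)$ and $|A_{s'}-A_s-hT|<\ep T$.
\item An \emph{outward block} of span $T'$, where $|T'-hT|\leq2\ep T$, starts at any angle and ends when $|Z|$ first equals $e^{T'}|Z_s|$. It \emph{succeeds} if $s'<\infty$ and $|A_{s'}-A_s-T'/v|<\ep T$.
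\end{itemize}
In both cases success also requires $K^{-1}<|Z_t|/|Z_s|<K$ for all $t\in[s,s']$. Put
\[
\xi_{\rm in}=\lambda-(q+\nu)h,\qquad \xi_{\rm out}=(\nu-q/v)h .
\]
By \eqref{eq-h} and \eqref{eq-legendre},
\begin{equation}\label{eq-cost}
\xi_{\rm in}+\xi_{\rm out}=\lambda-q\alpha=2-f(\alpha).
\end{equation}

\begin{lem}\label{lem-block}
There is a constant $C$, independent of $\ep$, such that for all large $T$ one can choose $K$ and $R$ as follows. If $s$ is a stopping time and $\rho_s(i|Z_s|)\geq R$, then given $\mcl F_s$ an inward block from $s$ succeeds with probability at least $e^{-(\xi_{\rm in}+C\ep)T}$, and an outward block from $s$ with $\mcl F_s$-measurable span succeeds with probability at least $e^{-(\xi_{\rm out}+C\ep)T}$.
\end{lem}
\begin{proof}
First take Brownian driving. For an inward block, weight by $M$. The block lasts for $u$-time $T$. By the ergodic theorem for \eqref{eq-theta}, $(A_{s'}-A_s)/T\to h$ in probability as $T\to\infty$, and the law of $\theta_{s'}$ tends to the invariant law. Both limits are uniform in $\theta_s\in[\pi/4,3\pi/4]$. So for large $T$, and then large $K$, the weighted probability of success is bounded below. On success,
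\[
\frac{M_{s'}}{M_s}\asymp e^{\lambda T-(q+\nu)(A_{s'}-A_s)}\leq e^{(\xi_{\rm in}+C\ep)T},
\]
which gives the bound.

For an outward block, weight by $N$. The total $u$-time is tight. So \eqref{eq-out} shows that $A_{s'}-A_s=T'/v+o(T)$ in probability, uniformly in $\theta_s$ and $T'$. For large $T$, and then large $K$, the block succeeds and $\Upsilon_{s'}\geq e^{-\ep T}\Upsilon_s$ with weighted probability at least $1/2$. On this event
\[
\frac{N_{s'}}{N_s}=e^{\nu T'-q(A_{s'}-A_s)}\Big(\frac{\Upsilon_{s'}}{\Upsilon_s}\Big)^{-\lambda_0}\leq e^{(\xi_{\rm out}+C\ep)T}.
\]

Now fix $T$ and $K$ and rescale so that $|Z_s|=1$. By \eqref{eq-flow}, a successful block has duration at most $C_T$. Its end time is continuous in $(\theta_s,T',W)$ at almost every successful Brownian path. Indeed $\Upsilon$ is strictly decreasing in an inward block, and in an outward block $|Z|$ crosses the final level immediately because $X\neq0$ there. The other conditions are strict inequalities, so success persists in a neighborhood of almost every such path. The parameters $(\theta_s,T')$ range over a compact set, where for outward blocks we include $\theta_s\in\{0,\pi\}$ as in Lemma~\ref{lem-step}. Hence Definition~\ref{def-local} and the portmanteau theorem give half of the Brownian lower bounds when $R$ is large.
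\end{proof}

\subsection{Events for the good points}

A \emph{trial} is specified by times $0\leq t_0<t_1\leq1$, which do not depend on $n$. We work conditionally on $\mcl F_{t_0}$, on the event $\{t_0\leq\ft\}$. Let $K_1=K_1(T)$ be a large constant, specified below, and put
\[
y_0=\Big(\frac{t_1-t_0}{K_1}\Big)^{1/2},\quad \bar n=\rho_{t_0}(iy_0),\quad R_n'=(R_n\log n)^{1/2},\quad J=\Big\lfloor\frac1T\log\frac{\bar n}{R_n'}\Big\rfloor .
\]
Then $\bar n=n^{1+o(1)}$ by \eqref{eq-macro}, $R_n=o(R_n')$ and $R_n'=o(\log n)$. Let $\mcl U$ be the set of vertices with $|Z_{t_0}-iy_0|\leq y_0/10$. By (K), $\mcl U$ has diameter $\asymp\bar n$ and cardinality $\asymp\bar n^2$, and its points have $\Upsilon_{t_0}\asymp\bar n$, with absolute constants.

For $z\in\mcl U$ we perform the following blocks in order, stopping at the first failure.
\begin{enumerate}
\item Perform $J$ inward blocks $[s_{j-1},s_j]$, starting from $s_0=t_0$. Put $r_j=|Z_{s_j}|$. For large $T$, success implies $|\log(r_{j-1}/r_j)-hT|\leq2\ep T$.
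\item Put $s_J'=s_J$. For $j=J,\dots,1$ perform an outward block $[s_j',s_{j-1}']$ which takes $|Z|$ from $r_j$ back to $r_{j-1}$.
\item Perform a \emph{final block} $[s_0',t_1]$, which succeeds if $|W_t-W_{s_0'}|<r_0/10$ throughout.
\end{enumerate}
We call $z$ \emph{good} if all $2J+1$ blocks succeed. The $r_j$ decrease geometrically. So if $t\in[s_j,s_j']$ and the blocks covering $[t_0,t]$ are successful, then
\begin{equation}\label{eq-geom}
\int_{s_j}^t|Z|\,dA\leq C_Tr_j,\qquad t-s_j\leq C_Tr_j^2 .
\end{equation}
We choose $K_1$ so that this forces $s_0'\leq t_1$.

\subsection{Analytic properties}

At time $s_j$ we have $\rho(X+ir_j)\asymp\Upsilon\asymp\bar ne^{-jT}$. By \eqref{eq-above} and \eqref{eq-geom},
\begin{equation}\label{eq-wide}
\rho_t(X_t+ir_j)\asymp_T\bar ne^{-jT}\geq R_n'\qquad\text{for all $t$ as in \eqref{eq-geom}.}
\end{equation}
In particular, every block which is performed starts with $\rho(i|Z|)\succeq_TR_n'$. Hence Lemma~\ref{lem-block} applies to all the inward and outward blocks. By Definition~\ref{def-local}, the final block succeeds with conditional probability at least $c_T$.

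Let $H$ be the event that $\ft\geq t_1$ and $|W_t-W_{t_1}|\leq y_0/10$ for all $t\in[t_1,\ft]$.

\begin{lem}\label{lem-good}
If $z$ is good and $H$ occurs, then within distance $O_T(R_n')$ of $z$ there is a site $z'\in\mcl A$ with $\omega(z')=n^{-\alpha+O(\ep)}$.
\end{lem}
\begin{proof}
In this proof constants may depend on $T$ and $y_0$, except for those in $O(\ep)$. At time $s_0'$ we have $|X|=(1-o(1))r_0$ and $r_0\geq0.9y_0$. The drift of $X$ points away from $0$, so $|X_t|\geq y_0/2$ on $[s_0',\ft]$. Hence $A$ increases by $O(1)$ on this interval, and by \eqref{eq-h},
\begin{equation}\label{eq-Agood}
A_\ft=JT\big(h+h/v+O(\ep)\big)+O(1)=(\alpha+O(\ep))\log n .
\end{equation}

Put $m_j=r_j/Y_{s_j'}$. For $t\geq s_j'$ we have $m_jS_t\leq r_j/|Z_t|$. Summing a geometric series over the later blocks gives $\int_{s_j'}^\ft m_jS\,dA\preceq1$. By \eqref{eq-below} and \eqref{eq-wide}, $\rho_\ft(X_\ft+im_jY_\ft)\succeq R_n'$. Now $m_J\leq\sqrt2$, $m_{j-1}\asymp m_j$ and $m_0Y_\ft\asymp1$. So (K) gives
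\[
\rho_\ft(X_\ft+iy)\succeq R_n'\qquad\text{for all }y\in[Y_\ft,5].
\]
Together with \eqref{eq-macro}, this shows that $z$ is joined to $o$ by a path at distance $\succeq R_n'$ from $\partial D_\ft$.

Since $\Upsilon_\ft\preceq R_n'$ and $\Upsilon_{t_0}\asymp\bar n$, the point $x\in\partial D_\ft$ nearest to $z$ is at distance $O(R_n')$ and lies on $\gamma$, far from $\partial D$. In particular $z\in\mcl V$, by (B) and since $\im F(z)\geq0.9y_0$. Proposition~\ref{prop-rw} and \eqref{eq-Agood} now give $G(z)=n^{-\alpha+O(\ep)}$.

Move from $z$ straight towards $x$ until the distance to $x$ is $R_n+2$, and let $z^*$ be the nearest vertex. Then $z^*$ is joined to $o$ at distance at least $R_n$ from $\partial D_\ft$. There is a lattice path of at most $10R_n$ edges from $z^*$ which ends with a circuit around $x$. It must meet $\gamma$. Let $z'$ be its last vertex before it first does so. A lattice path of $O(R_n')$ edges in $D_\ft$ joins $z'$ to $z$, so $\omega(z')=G(z)n^{o(1)}$. By (B), the images of $z$ and $z'$ under $F$ and under $F_\ft$ differ by $o(1)$. Hence $z'\in\mcl P$, and so $z'\in\mcl A$.
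\end{proof}

\subsection{Probabilistic properties}

Give each block the weight $\one_{\{\text{success}\}}/p$, where $p$ is its conditional probability of success given the past at its starting time. Let $U(z)$ be the product of the weights of the blocks of $z$. By \eqref{eq-cost} and Lemma~\ref{lem-block}, with $\xi=2-f(\alpha)+2C\ep>0$,
\begin{equation}\label{eq-U}
\EE[U(z)\,|\,\mcl F_{t_0}]=1,\qquad U(z)\leq C_T(\bar n/R_n')^{\xi}\,\one_{\{z\text{ good}\}} .
\end{equation}

\begin{prop}\label{prop-two}
For all $z,z'\in\mcl U$,
\[
\EE[U(z)U(z')\,|\,\mcl F_{t_0}]\leq C_T\Big(\frac{\bar n}{|z-z'|\vee1}\Big)^{\xi},
\]
where $C_T$ does not depend on the trial.
\end{prop}
\begin{proof}
Put $d=|z-z'|$. If $d\preceq_TR_n'$, the bound follows from \eqref{eq-U}. So assume that $d/R_n'$ exceeds a large constant depending on $T$. Let $k$ be the least integer with $\bar ne^{-kT}\leq c_Td$, where $c_T$ is a small constant. Then $0\leq k\leq J$. We claim that if both points are good, then
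\begin{equation}\label{eq-disjoint}
s_k'(z)<s_k(z')\qquad\text{or}\qquad s_k'(z')<s_k(z).
\end{equation}

Let $s\geq t_0$ be the first time at which the hyperbolic distance between $Z(z)$ and $Z(z')$ equals a large constant $C_1=C_1(T)$. Up to time $s$, (K) gives $\Upsilon\succeq_Td$ for both points. So $s$ occurs before either point finishes its inward blocks. At time $s$, (K) gives $\Upsilon\asymp_Td$ for both points.

During a successful inward block $S\succeq_T1$. Hence at time $s$ we have $|\log(Y(z)/Y(z'))|\geq C_1-C_T$, with $C_T$ independent of $C_1$. By symmetry suppose that $Y_s(z)$ is the smaller height, and let $s\in[s_j(z),s_{j+1}(z))$. By \eqref{eq-geom}, if $C_1$ is large enough then
\[
s_j'(z)-s\leq C_TY_s(z)^2\leq Y_s(z')^2/100 .
\]
By \eqref{eq-flow}, $\Upsilon(z')$ decreases by less than a factor of $2$ during $[s,s_j'(z)]$. If $c_T$ is small enough, then $k\geq j$, and the value of $\Upsilon(z')$ at time $s_k(z')$ is less than half of its value at time $s$. Hence $s_k'(z)\leq s_j'(z)<s_k(z')$. This proves \eqref{eq-disjoint}.

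Consider the first alternative in \eqref{eq-disjoint}. Let $U^-$ be the product of the weights of the blocks of $z$ up to time $s_k'(z)$. Let $U^+$ be the product of the weights of the blocks of $z'$ from time $s_k(z')$ on, or $0$ if an earlier block of $z'$ failed. We have omitted $k$ outward blocks and the final block of $z$, and $k$ inward blocks of $z'$. Hence $U(z)U(z')\leq C_Te^{kT\xi}U^-U^+$.

The variable $U^-\one_{\{s_k'(z)<s_k(z')\}}$ is measurable at time $s_k(z')$ and has conditional mean at most $1$ given $\mcl F_{t_0}$. The conditional mean of $U^+$ given the past at time $s_k(z')$ is at most $1$. So the first alternative contributes at most $C_Te^{kT\xi}\preceq_T(\bar n/d)^\xi$. The second alternative is symmetric.
\end{proof}

\section{Lower bounds for the multifractal spectrum}\label{sec-lower}

\subsection{Counting accessible sites}

\begin{prop}\label{prop-lower}
Let $\alpha>1/2$ and $\ep>0$. Let $\mcl N$ be the number of $z\in\mcl A$ with $n^{-\alpha-\ep}\leq\omega(z)\leq n^{-\alpha+\ep}$. Then $\EE\mcl N\geq n^{f(\alpha)-\ep}$ for large $n$. If $f(\alpha)>0$, then also $\PP(\mcl N\geq n^{f(\alpha)-\ep})\to1$.
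\end{prop}
\begin{proof}
It suffices to prove this for small $\ep$, with $O(\ep)$ in place of $\ep$. By Lemma~\ref{lem-good} it is enough to count good points on the event $H$, since each accessible site arises from at most $n^{o(1)}$ of them.

For the expectation use the trial $t_0=0$, $t_1=1$. If there is a good point, then $W$ is bounded by $C_T$ on $[0,1]$, by \eqref{eq-flow} and \eqref{eq-geom}. In that case $\ft\geq1$ and $[1,\ft]$ covers at most one edge, so $H$ occurs. By \eqref{eq-U}, each point of $\mcl U$ is good with probability $\succeq_T\bar n^{-\xi}$. Thus $\EE\mcl N\geq n^{2-\xi-o(1)}$, as required.

Now suppose that $f(\alpha)>0$, and take $\ep$ so small that $\xi<2$. In any trial, Proposition~\ref{prop-two} gives
\[
\EE\Big[\Big(\sum_{z\in\mcl U}U(z)\Big)^2\,\Big|\,\mcl F_{t_0}\Big]\leq C_T\bar n^4 .
\]
By the Paley--Zygmund inequality and \eqref{eq-U}, with conditional probability at least $p=p(T)>0$ there are at least $c_T\bar n^{2-\xi}$ good points. This event belongs to $\mcl F_{t_1}$, and $p$ does not depend on the trial.

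Fix $m$, and run $m$ trials on consecutive intervals with endpoints $0=t^0<t^1<\dots<t^m<1$. The driving function converges in law to $\sqrt\kappa$ times a Brownian motion, and $\ft\to1$ in probability. So we can choose each $1-t^{i+1}$ so small compared with $1-t^i$ that, for large $n$, the event $H$ of each trial fails with probability at most $m^{-2}$. With probability at least $1-(1-p)^m-1/m$, all of these events occur and some trial has $n^{2-\xi-o(1)}$ good points. Since $m$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Proof of Theorems~\ref{thm-main} and~\ref{thm-acc}}

\emph{Moments.} Apply Proposition~\ref{prop-upper} with $q-2\ep$ in place of $q$, multiply by $e^{-qj}$, and sum over $j$. Since $\mcl A\subset\mcl P$ and $\tau$ is continuous, letting $\ep\to0$ gives the upper bound in part (i) of both theorems. Proposition~\ref{prop-lower} with $\alpha=\tau'(q)$, together with \eqref{eq-legendre}, gives the lower bounds.

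\emph{Theorem~\ref{thm-main}(ii) and (iii).} Let $\alpha>1/2$. Summing Proposition~\ref{prop-upper} over $j\leq\alpha\log n$ gives, for each $q>0$,
\[
\EE\,\#\{z\in\mcl P:\omega(z)\geq n^{-\alpha}\}\leq n^{q\alpha-\tau(q)+o(1)}.
\]
The infimum of $q\alpha-\tau(q)$ over $q>0$ is $f(\alpha\wedge\alpha_0)$. Markov's inequality gives the upper bound in (ii). It also shows that the set is empty with probability tending to $1$ when $\alpha<\alpha_-$. The matching lower bounds follow from Proposition~\ref{prop-lower}, applied with an exponent slightly smaller than $\alpha\wedge\alpha_0$.

\emph{Theorem~\ref{thm-acc}(ii) and (iii).} Cover $[\alpha_1,\alpha_2]$ by finitely many short intervals. On each of them apply Proposition~\ref{prop-upper}, with $\tau'(q)$ equal to the midpoint, and then Markov's inequality. By \eqref{eq-legendre} this gives the upper bound in (ii). The lower bound is Proposition~\ref{prop-lower}, applied at an interior point where $f$ is nearly maximal.

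Finally, let $\kappa\neq4$ and $\alpha>\alpha_+$. The solution of $\tau'(q)=\alpha$ is negative. Summing Proposition~\ref{prop-upper} over $j\geq\alpha\log n-1$ shows that the expected number of accessible sites with $\omega\leq n^{-\alpha}$ is at most $n^{f(\alpha)+o(1)}$, which tends to $0$. Together with (ii), this proves (iii). \qed

\appendix

\section{Proof of Corollary~\ref{cor-models}}\label{sec-models}

In this appendix we explain how the known convergence results give Definition~\ref{def-local}. Each of the five curves is drawn as a simple path; for the FK--Ising interface this is done by cutting corners on the medial lattice. We take $\LL$ to be the superposition of the graphs which carry the curve and the domain boundary.

Take any sequence of initial segments $\gamma[0,\sigma]$ and scales $y$ with $\rho:=\rho_\sigma(iy)\to\infty$. We must show that the conditional laws of the driving functions, computed with the maps $F_\sigma/y$, converge to the law of $\sqrt\kappa$ times a Brownian motion. By (B) we may let the curve finish its current step. After translating and dividing by $\rho$, we may pass to a subsequence along which the marked domains converge in the Carath\'eodory sense. By the domain Markov property, the rest of the curve is the same model in a subdomain of $D_\sigma$. This subdomain is obtained by removing at most a layer of bounded width along the curve, and the pockets which this layer cuts off. It therefore has the same Carath\'eodory limit.

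\emph{Harmonic explorer and Peano curve.} For these models we use \cite[Proposition~4.1]{ss} and \cite[Proposition~4.3]{lsw04}, which give the following estimate for an arbitrary domain and normalization. Suppose that at some step the current domain has inradius at least $R(\delta)$ about the preimage of $i$. Continue until the first step at which the capacity time has increased by $\delta^2$ or the driving function has moved by $\delta$. Then the conditional expectations of $\Delta W$ and of $(\Delta W)^2-\kappa\,\Delta t$ are $O(\delta^3)$. By (K), the inradius condition persists as long as the rescaled time and driving function stay bounded. The Skorokhod embedding argument of \cite[Section~3.3]{lsw04}, started at time $\sigma$, gives the required convergence.

\emph{Loop-erased random walk.} Here the rest of the curve is a chordal loop-erased walk in the grid domain $D_\sigma$ itself. The convergence of its driving function as the inradius about the preimage of $i$ tends to infinity, with no regularity assumption on the boundary, is proved in \cite[Section~5]{uch}.

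\emph{FK--Ising model and percolation.} Both models satisfy the crossing condition of Kemppainen and Smirnov \cite[Section~4]{ks}. This condition is formulated for all stopping times, so it passes to our conditional laws with the same constants. By \cite[Theorem~1.5]{ks}, the driving functions are tight and have uniform exponential moments. A subsequential limit is identified by an observable, as in \cite{cdhks}. For the FK--Ising model the limiting martingales are $(g_t'(w)/(g_t(w)-W_t))^{1/2}$. For percolation they are Cardy's function of $(g_t(x)-W_t)/(g_t(x)-g_t(x'))$, where $x'<0<x$. Expanding at infinity shows that $W_t$ and $W_t^2-\kappa t$ are martingales, and L\'evy's theorem applies.

This identification needs the observable to converge along every Carath\'eodory convergent sequence of marked domains. For the FK--Ising model that is \cite[Theorem~2.2]{smi10}. For percolation it is the extension of Smirnov's theorem \cite{smi01} to rough domains; see \cite{cn,bcl}. We recall the Russo--Seymour--Welsh (RSW) argument for this extension, since our limiting domains may be unbounded.

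Map the four-pointed domain conformally onto a rectangle $Q$, and let $Q_\delta$ be the set of points of $Q$ at distance more than $\delta$ from $\partial Q$. The rescaled preimages of $Q_\delta$ converge to a Jordan quadrilateral, to which Smirnov's theorem applies. If there is an open left--right crossing of $Q_\delta$, condition on the lowest one. By Cardy's formula, its endpoints are unlikely to be near the corners. By \cite[Corollary~4.18]{pom} the top and bottom of $Q$ are joined by a path whose preimage has diameter $O(\rho)$. The crossing meets this path, so RSW confines it, with probability close to $1$ uniformly in $\delta$, to distance $O(\rho)$ from the center of the domain. Its endpoints are then within distance $o_\delta(1)\rho$ of the boundary. With probability $1-o_\delta(1)$, RSW circuits about the endpoints in the unexamined region join the crossing to the boundary, and by (B) they land on the left and right sides of $Q$. So the lower limit of the crossing probability is at least Cardy's value. The same argument for closed top--bottom crossings gives the reverse inequality.

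Thus all five models are locally $\SLE_\kappa$ with the stated values of $\kappa$, and Theorems~\ref{thm-main} and~\ref{thm-acc} apply. \qed

\end{document}
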